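\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{One node suffices to distinguish $C$ from $C^-$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a determinantal 3-form to a curve with stable reduction and show that it obstructs algebraic equivalence between any nonzero multiples of $C$ and $C^-$. It follows that a curve over $\Q$ whose stable reduction at some odd prime has exactly one non-separating node is either hyperelliptic or has Ceresa cycle of infinite order in the Griffiths group. In genus at least 9 the same holds for every irreducible singular reduction.
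\end{abstract}
\maketitle

\section{Introduction}
Ceresa \cite{ceresa} proved that a very general complex curve $C$ of genus $g\ge3$ is not algebraically equivalent to its reflection $C^-$ in the Jacobian $J(C)$. His theorem does not say which curves are general enough. For hyperelliptic curves the cycle $C-C^-$ is algebraically trivial, and for Picard curves a multiple of it is \cite{LS}. The first explicit nontrivial example, the Fermat quartic \cite{harris}, \cite{bloch}, was found with the help of its symmetries. In this article we show that a single node in a single reduction settles the question.

Zharkov \cite{zharkov} proved a tropical version of Ceresa's theorem by integrating a determinantal form, and proposed such forms as a route to classical inequivalences. The difficulty is that the edge lengths coming from a discrete valuation are integers, and then the tropical invariant has finite order \cite{CEL}. Shnidman and Sweeting \cite{SS} have recently related this finite invariant to the $\ell$-adic Abel--Jacobi map. Combining it with global information, they obtain infinite order for a positive proportion of plane curves. Primes of good reduction give an algorithm which can certify infinite order in the Chow group for a given curve \cite{ELS}.

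Our tool is a determinantal form which lives on the annuli over the edges of the tropical curve. It takes values in a vector space over a field of characteristic zero, so it detects infinite order at one place, with no hypothesis on the Galois representation or on the endomorphisms of $J(C)$. It measures the failure of Griffiths transversality for the monodromy operator on the fundamental group.

Suppose $C$ has stable reduction $C_0$ at a place of a complex function field, or at a $p$-adic place with ramification index less than $p-1$. We prove that \emph{$C-C^-$ is torsion modulo algebraic equivalence if and only if $C$ is hyperelliptic} in two cases: when $C_0$ has exactly one non-separating node (Theorem \ref{thm:one}), and when $C_0$ is irreducible and singular and $g\ge9$ (Theorem \ref{thm:irr}). For instance, the cycle has infinite order for every plane curve of degree at least 4 over $\Z$ whose discriminant is squarefree, or just exactly divisible by one odd prime. We also treat several kinds of reducible fibres. In particular, over a function field Zharkov's conclusion holds for \emph{every} classical lift of a trivalent tropical curve whose edge lengths avoid finitely many hyperplanes (Theorem \ref{thm:red}). The method says nothing when $J(C)$ has potentially good reduction, and we do not classify all the reducible fibres to which it applies.

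\section{Tropical curves and annuli}
\subsection{Stable curves and their graphs}
Throughout, $K$ is a field with a normalized discrete valuation $v$, of one of two kinds:
\begin{itemize}
\item a finite extension of $\Q_p$ with $v(p)<p-1$;
\item the function field of a complex algebraic curve, with $v$ given by a point.
\end{itemize}
We write $R$ for the completed strict henselization of the valuation ring, $\m=(\pi)$ for its maximal ideal and $k$ for the residue field. Thus $k$ is algebraically closed and $\operatorname{char}k\ne2$. Since $v_p(n)\le (n-1)/(p-1)$, we have
\begin{equation}\label{eq:small}
t^{n-1}/n\in\m\qquad\text{for all } t\in\m,\ n\ge2 .
\end{equation}

Let $C$ be a smooth projective curve of genus $g\ge3$ over $K$ which has stable reduction. Let $\mathcal C$ be the stable model over $R$, let $C_0$ be its special fibre, and put $E=H^0(\mathcal C,\omega_{\mathcal C/R})\cong R^g$. At a node $e$ of $C_0$ we can choose coordinates such that
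$$\widehat\cO_e=R[[z,w]]/(zw-t_e).$$
The tropical curve $\Gamma$ of $C$ is the dual graph of $C_0$, the edge $e$ having length $\ell_e=v(t_e)$. Every $\omega\in E$ has an expansion
\begin{equation}\label{eq:expansion}
\omega=\Big(a_0+\sum_{n\ge1}a_nz^n+\sum_{n\ge1}b_nw^n\Big)\frac{dz}z ,
\end{equation}
and we regard $a_n,b_n$ as elements of $E^*$. The residues $a_0$ at all the nodes satisfy Kirchhoff's law and give a surjection $E\to H_1(\Gamma,R)$ onto the tropical 1-forms. In particular, $a_0=0$ at a separating node and $a_0(E)=R$ at a non-separating one.

\subsection{The determinantal 3-form}
\begin{definition}
The \emph{determinantal form} of $C$ is
$$\Omega=\sum_e\ell_e\,\Omega_e\in{\textstyle\bigwedge^3}E^*,\qquad\text{where}\quad \Omega_e=\sum_{n\ge1}\frac{t_e^{\,n}}n\;a_0\wedge a_n\wedge b_n .$$
\end{definition}
If $\omega_2,\omega_3$ have no residue on the annulus $|t_e|<|z|<1$, then
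$$\Omega_e(\omega_1,\omega_2,\omega_3)=\Res(\omega_1)\cdot\Res\Big(\omega_3\int\omega_2\Big).$$
The last factor is the double index of Besser \cite{besser}. Such triples span $\bigwedge^3E$, and both factors change sign with the orientation of the annulus. So $\Omega_e$ does not depend on the coordinates.

For a node $e$ of any proper nodal curve $Y$ over $k$ we put
$$\tau_e=a_0\wedge a_1\wedge b_1\in{\textstyle\bigwedge^3}H^0(Y,\omega_Y)^*.$$
This is the determinant of the 1-jets of three sections at the node, and it is well defined up to a nonzero factor. By \eqref{eq:small}, the form $\Omega_e/t_e$ is integral and reduces to $\tau_e$ modulo $\m$.

\subsection{Iterated integrals and monodromy}\label{sec:H}
After an unramified extension we may assume that the nodes of $C_0$ are split and that there is a point $x\in C(K)$ reducing to a smooth point. Let $\mathfrak a$ be the augmentation ideal of the geometric fundamental group of $(C,x)$, and put $\cH=(\mathfrak a/\mathfrak a^3)^*$. In each of the Betti, \'etale and de Rham realizations there is an exact sequence
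\begin{equation}\label{eq:H}
0\to H^1(C)\to\cH\to\ker\big(H^1(C)^{\otimes2}\to H^2(C)\big)\to0 .
\end{equation}
It is strict for the Hodge filtration $F$.

On a Riemann surface, $\cH$ consists of the iterated integrals $\sum\int\alpha_i\beta_i+\int\psi$, viewed as functions on loops at $x$, where the 1-forms $\alpha_i,\beta_i$ are closed and $\sum\alpha_i\wedge\beta_i+d\psi=0$. Such an integral lies in $F^j$ if each of its terms contains at least $j$ forms of type $(1,0)$ (see \cite{hain}). The space $F^2\cH$ is spanned by the integrals $\int\omega\omega'$ of holomorphic forms.

The de Rham realization carries a nilpotent operator $N$. In the function field case $N$ is $\frac1{2\pi i}$ times the logarithm of the local monodromy, a horizontal endomorphism over a punctured disc. In the $p$-adic case it is Fontaine's monodromy operator, and we use the following description of it.

\medskip\noindent\emph{Comparison theorem} (Andreatta, Iovita and Kim \cite{AIK}). Let $K_0$ be the maximal unramified subfield of $K$. Lift the minimal regular model of $(C,x)$ along $\cO_{K_0}[[Z]]\to\cO_K$, $Z\mapsto\pi$, so that its nodes become $zw=Z$. The spaces $\cH$ of the fibres form a filtered bundle on the open unit disc with a logarithmic Gauss--Manin connection. Then the $p$-adic realization of $\cH$ is semistable, and this bundle is $D_{\rm st}(\cH)\otimes\cO$ with the connection $d\pm N\,dZ/Z$. Its filtered fibre at $Z=\pi$ is $D_{\rm st}(\cH)\otimes K=D_{\rm dR}(\cH)$.
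\medskip

We call $N$ \emph{transversal} on a filtered space if $NF^j\subset F^{j-1}$ for all $j$. This is automatic on $H^1(C)$, whose filtration has two steps. Hence it holds on the outer terms of \eqref{eq:H}, and so $NF^2\cH\subset F^1\cH+H^1(C)$. The class of $N\int\omega_2\omega_3$ modulo $F^1\cH$ therefore lies in $H^1(C)/F^1=H^1(C,\cO)$. We denote its Serre pairing with a holomorphic form $\omega_1$ by
$$\delta_N(\omega_1,\omega_2,\omega_3).$$
If $N$ is transversal on $\cH$, then $\delta_N=0$.

\section{Algebraic cycles in $J(C)$}
Let $W_d\subset J(C)$ be the Abel--Jacobi image of $C^d$, and let $W_d^-=(-1)_*W_d$. Algebraic equivalence is always taken over an algebraic closure of $K$. In the function field case this amounts to working on a very general fibre.

\begin{theorem}\label{thm:obstruction}
If $\Omega\ne0$, then $W_d-W_d^-$ has infinite order modulo algebraic equivalence for $d=1,\dots,g-2$.
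\end{theorem}

\begin{theorem}\label{thm:one}
Suppose $C_0$ has exactly one non-separating node. Then either $C$ is hyperelliptic, or $W_d-W_d^-$ has infinite order modulo algebraic equivalence for $d=1,\dots,g-2$.
\end{theorem}

\begin{remark}
In Theorem \ref{thm:one} the fibre $C_0$ may be hyperelliptic, and it may have any number of separating nodes. The hypothesis holds, for example, when the special fibre of the N\'eron model of $J(C)$ is a connected semiabelian variety of toric rank one. The tropical Jacobian is then a circle, so it carries no obstruction of its own.
\end{remark}

\subsection{Algebraic cycles and transversality}
\begin{lemma}\label{lemma:transversal}
If $W_d-W_d^-$ is torsion modulo algebraic equivalence for some $1\le d\le g-2$, then $N$ is transversal on $\cH$.
\end{lemma}
\begin{proof}
We use rational coefficients. Write $[C]=\sum C_{(j)}$ for Beauville's decomposition, so that $n_*C_{(j)}=n^{j+2}C_{(j)}$. The component of level one of $W_d-W_d^-$ is a nonzero multiple of the Pontryagin product $C_{(0)}^{*(d-1)}*C_{(1)}$. Multiplication by $C_{(0)}$ is the lowering operator of a locally finite action of $\mathfrak{sl}_2$ on cycles modulo algebraic equivalence, in which $C_{(1)}$ has weight $g-3$ (see \cite[\S1]{moonen}). As $d-1\le g-3$, the hypothesis implies that $C_{(1)}$ is algebraically trivial.

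So, after a finite extension of $K$, the cycle $C_{(1)}$ is the image under a correspondence of a divisor of degree zero on a curve $B$ with semistable reduction. The extension only rescales $N$. We work with semistable Galois representations, or with variations of mixed Hodge structure on a punctured disc. The Abel--Jacobi class of the divisor is an extension
$$0\to H_1(B)\to M\to\mathbf 1\to0,\qquad F^{-1}M=M .$$

The Abel--Jacobi class of $C-C^-$ is twice that of $C_{(1)}$, because $n_*$ acts on $H_3(J(C))$ by $n^3$. Put $V=\operatorname{Hom}(\mathfrak a/\mathfrak a^2,\mathfrak a^2/\mathfrak a^3)$. By the theorem of Harris and Pulte \cite{pulte}, \cite{hain}, and its \'etale version \cite[Theorem 3]{HM}, the class of $\mathfrak a/\mathfrak a^3$ in $\operatorname{Ext}^1(\mathbf 1,V)$ is the image of the Abel--Jacobi class of $C-C^-$ under a morphism $H_3(J(C))(-1)\to V$. Hence there is a morphism
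$$M\to\operatorname{Hom}(\mathfrak a/\mathfrak a^2,\mathfrak a/\mathfrak a^3)$$
which sends the lifts of $1$ to splittings. (In the Hodge case this morphism is unique on each fibre, since $V$ has weight $-1$, and so it is a morphism of variations.)

A lift of $1$ in $F^0M$ gives a filtered splitting $\sigma$. Since $F^{-1}M=M$, we have $[N,\sigma]\in F^{-1}V$. The operator $N$ is transversal on $\mathfrak a/\mathfrak a^2$ and on $\mathfrak a^2/\mathfrak a^3$. Therefore it is transversal on $\mathfrak a/\mathfrak a^3$, and on its dual $\cH$.
\end{proof}

\subsection{Dehn twists and the determinantal form}
Let $X$ be a compact Riemann surface, and let $A\subset X\setminus\{x\}$ be an annulus with coordinate $z$. On $A$ we expand holomorphic forms as $\sum_{n\in\Z}a_nz^n\,dz/z$.

\begin{lemma}\label{lemma:twist}
Let $T$ be the Dehn twist in $A$ and let $N=\frac1{2\pi i}\log T^*$. Then, with a universal sign,
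$$\delta_N=\pm\sum_{n\ge1}\frac1n\,a_0\wedge a_n\wedge a_{-n}.$$
\end{lemma}
\begin{proof}
Write $z=re^{2\pi i\theta}$. We represent $T$ by $(r,\theta)\mapsto(r,\theta+\rho(r))$, where $\rho$ passes from $0$ to $1$ inside a relatively compact annulus $A'\subset A$. Put $\eta=d\rho$.

For three holomorphic forms write $\omega_j=\alpha_j+df_j$, where $f_j$ is smooth on $X$, $f_j(x)=0$, and on $A'$
$$f_j=a_0(\omega_j)\log r+\sum_{n\ne0}a_n(\omega_j)\frac{z^n}n,\qquad \alpha_j=c_j\,d\theta,\qquad c_j=2\pi i\,a_0(\omega_j).$$
If $f(x)=0$, then on loops at $x$ one has $\int df\,\alpha=\int f\alpha$ and $\int\alpha\,df=-\int f\alpha$. Hence
$$\int\omega_2\omega_3=\int\alpha_2\alpha_3+\int\beta,\qquad\beta=f_2\alpha_3-f_3\alpha_2+f_2\,df_3 .$$
On $A'$ we have $d\beta=\omega_2\wedge\omega_3-\alpha_2\wedge\alpha_3=0$. The period of $\beta$ over a circle $|z|=r$ in $A'$ is $b=\oint f_2\,df_3$.

The $m$-th power of $T$ changes $\alpha_j$ by $mc_j\eta$. It changes $\beta$ by $mb\eta$ plus the differential of a function supported in $A'$. Taking the term linear in $m$ gives
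\begin{align*}
(\log T^*)\int\omega_2\omega_3&=c_2\int\eta\,\alpha_3+c_3\int\alpha_2\,\eta+b\int\eta\\
&=c_2\int\eta\,\omega_3+c_3\int\omega_2\,\eta+\int\psi,
\end{align*}
where $\psi=(b+c_2f_3-c_3f_2)\,\eta$.

There is a $(1,0)$-form $\phi$ on $X$ with $d\phi=d\psi$. Replacing $\psi$ by $\phi$ in the last expression gives an element of $F^1\cH$. So modulo $F^1\cH$ we are left with the class of $\psi-\phi$ in $H^1(X)$. Its cup product with $\omega_1$ is $\int_X\psi\wedge\omega_1$. Over every circle $|z|=r$ in $A'$,
\begin{align*}
\oint(b+c_2f_3-c_3f_2)\,\omega_1&=c_1\oint f_2\,df_3+c_2\oint f_3\,df_1+c_3\oint f_1\,df_2\\
&=(2\pi i)^2\sum_{n\ge1}\frac1n\,(a_0\wedge a_n\wedge a_{-n})(\omega_1,\omega_2,\omega_3).
\end{align*}
It remains to integrate against $\eta$, which has total integral 1. The two factors $2\pi i$ are absorbed by $N$ and by the Serre pairing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
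By Lemma \ref{lemma:transversal} it is enough to show that $\delta_N=\pm\Omega$.

Consider the Kuranishi family of a complex stable curve with a marked smooth point. The monodromy around the divisor $t_e=0$ is the Dehn twist in the annulus $zw=t_e$, on which $a_{-n}=t_e^{\,n}b_n$. By Lemma \ref{lemma:twist}, the corresponding horizontal operator $N_e$ satisfies $\delta_{N_e}=\pm\Omega_e$. Along an arc on which $t_e$ vanishes to order $\ell_e$ we have $N=\sum\ell_eN_e$, so $\delta_N=\pm\Omega$. This settles the function field case. The same identity holds along a formal arc, by pulling back. There $N$ is, up to sign, the unique horizontal endomorphism of the canonical extension whose value at the origin is the residue of the connection.

In the $p$-adic case we reduce to this as in \cite{AIK}. Take the lift over $\cO_{K_0}[[Z]]$ from Section \ref{sec:H}. In its stable model $t_e$ is a unit times $Z^{\ell_e}$. An embedding $K_0\subset\C$ turns it into a formal arc of complex curves. The Gauss--Manin connection and the Hodge filtration are algebraic, so $\delta_N=\pm\Omega$ holds over $K_0((Z))$. The left side converges for $0<|Z|<1$ by the comparison theorem. So does the right side, because the coefficients $a_n,b_n$ are defined over $\cO_{K_0}[[Z]]$. Now put $Z=\pi$.
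\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}
Let $e$ be the non-separating node and $t=t_e$. Then $\Omega=\ell_e\Omega_e$. Choose $\omega_1\in E$ with $a_0(\omega_1)=1$, and put $E_0=\ker a_0$. Let $(s)\ne0$ be the ideal generated by all the coefficients $a_n(\omega),b_n(\omega)$ with $\omega\in E_0$. It does not depend on the coordinates at $e$.

We will use Serre duality in the following form. Let $A=R/I$, where $0\ne I\subset\m$, and let $U=\mathcal C_A\setminus\{e\}$. The functions on the punctured formal neighbourhood of $e$ form the ring $A((z))\times A((w))$. Write $\Res$ for the sum of the residues on the two branches. An element $h$ of this ring is congruent modulo $\widehat\cO_e\otimes A$ to a regular function on $U$ if and only if $\Res(h\omega)=0$ for all $\omega\in E$.

\begin{lemma}\label{lemma:content}
In any coordinates, $a_1(E_0)=b_1(E_0)=(s)$.
\end{lemma}
\begin{proof}
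Suppose that $a_1(E_0)\subset I=\m s$. Duality applies to $h=(z^{-1}-a_1(\omega_1),0)$ and gives a function $u$ on $U$. On the normalization of the component through $e$, the reduction $\bar u$ has a single simple pole, at the first branch. So $\bar u$ is a coordinate there, and it is constant on each tree of components attached to this one. After subtracting a constant, $\bar u$ vanishes at the second branch, and $u$ is invertible on $U$.

For $\omega\in E_0$ write $\omega=s\omega'$ near $e$. The equations $\Res(u^n\omega)=0$ give $\Res(\bar u^n\bar\omega')=0$ for all $n\in\Z$. Since $\bar\omega'$ has no pole on either branch, this forces $\bar\omega'=0$. That contradicts the definition of $s$. The argument for $b_1$ is the same.
\end{proof}

For each choice of coordinates, the equation $z+w=0$ defines a subscheme $D\subset\mathcal C$ which is finite and flat of degree two over $R$. Let $I(D)$ be the ideal of $2\times2$ minors of the restriction map $E\to\omega_{\mathcal C/R}|_D$. It measures how far $D$ is from moving in a pencil.

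\begin{lemma}\label{lemma:involution}
If $0\ne I(D)\subset\m$, then there are coordinates at $e$ in which $a_n\equiv b_n \pmod{I(D)}$ on $E$ for all $n\ge1$.
\end{lemma}
\begin{proof}
Put $I=I(D)$. Write $\omega_1=\phi\,dz/z$, where $\phi$ is a unit, and let $h=1/(\phi\,(z+w))$. The number $\Res(h\omega)\in A$ depends only on $\omega|_D$, which modulo $I$ is a scalar multiple of $\omega_1|_D$. It vanishes for $\omega=\omega_1$. So there is a function $u$ on $U$ with $u-h\in\widehat\cO_e\otimes A$.

Lift $1/u$ to an element $y\in\widehat\cO_e$ which is a unit times $z+w$. Then $\widehat\cO_e$ is free of rank two over $R[[y]]$, and its involution $\iota$ over $R[[y]]$ exchanges the two branches. The elements $\iota z$ and $w$ have the same divisor, so $z\cdot\iota z=t\varepsilon$ with $\varepsilon$ a unit of $R[[y]]$. Take $z/\sqrt\varepsilon$ and its image under $\iota$ as new coordinates. In these coordinates
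$$\omega+\iota^*\omega=\sum_{n\ge1}(a_n-b_n)(z^n-w^n)\frac{dz}z\ \in\ R[[y]]\,dy .$$
Modulo $I$, the coefficient of $y^{n-1}dy$ in this form is $\Res(u^n\omega)=0$. The lemma follows.
\end{proof}

\begin{lemma}\label{lemma:improve}
Assume $\Omega_e=0$. Let $0\ne I\subset(s)$ be an ideal. Suppose that in some coordinates $(a_n-b_n)(E_0)\subset I$ and $(a_n-b_n)(E)\subset s^{-1}I$ for all $n\ge1$. Then $I(D)\subset\m I$ for some $D$.
\end{lemma}
\begin{proof}
The vanishing of $\Omega_e$ means that
$$\sum_{n\ge1}\frac{t^{n-1}}n\,a_n\wedge(b_n-a_n)=0\quad\text{on }E_0 .$$
By \eqref{eq:small} we get $a_1\wedge(b_1-a_1)\equiv0\pmod{\m sI}$ on $E_0$. By Lemma \ref{lemma:content} the functional $a_1/s$ is primitive on $E_0$. Hence $b_1\equiv ca_1\pmod{\m I}$ on $E_0$ for some $c\in1+s^{-1}I$. The element $c$ is a unit, since $b_1(E_0)=(s)$.

Let $D$ be given by $z+cw=0$. On $D$ we have $z^2=-ct$, and \eqref{eq:expansion} restricts to $(\phi_0+\phi_1z)\,dz/z$, where
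\begin{align*}
\phi_0&=a_0+\sum_{j\ge1}(-ct)^j\,(a_{2j}+c^{-2j}b_{2j}),\\
\phi_1&=\sum_{j\ge0}(-ct)^j\,(a_{2j+1}-c^{-2j-1}b_{2j+1}).
\end{align*}
Thus $\phi_1(E_0)\subset\m I$, $\phi_0(E_0)\subset(ts)$ and $\phi_1(\omega_1)\in s^{-1}I$. So all the minors lie in $\m I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Suppose that $C$ is not hyperelliptic and that $\Omega_e=0$. The canonical bundle of $C$ is very ample. So on the relative Hilbert scheme of two points of $\mathcal C$, the ideal of minors of the restriction map is trivial over the generic point of $R$, and contains a power of $\pi$. This power lies in every $I(D)$, so there is a smallest ideal $I$ of the form $I(D)$.

The hypothesis of Lemma \ref{lemma:improve} holds trivially for the ideal $(s)$. Hence $I\subset\m s$. By Lemma \ref{lemma:involution} the hypothesis then holds for $I$, and Lemma \ref{lemma:improve} produces a smaller ideal. This contradiction shows that $\Omega\ne0$, and Theorem \ref{thm:obstruction} applies.
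\end{proof}

\begin{corollary}\label{cor:plane}
Let $C$ be a smooth plane curve given by an integral form of degree at least 4, with discriminant $\Delta$. Suppose that $v_p(\Delta)=1$ for some odd prime $p$, or that $\Delta$ is squarefree. Then $C-C^-$ has infinite order modulo algebraic equivalence.
\end{corollary}
\begin{proof}
If $v_p(\Delta)=1$, then the only singularity of the reduction modulo $p$ is one node \cite{PS}. The reduction is then irreducible and stable. As $C$ is not hyperelliptic, Theorem \ref{thm:one} applies when $p$ is odd. If $\Delta$ is squarefree, then $J(C)$ is semistable. It must have an odd prime of bad reduction, because no nonzero semistable abelian variety over $\Q$ has good reduction outside $2$ \cite{BK}.
\end{proof}

An example in each degree $n\ge4$ is $x^n+y^n+xyz^{n-2}+pz^n=0$, for any prime $p\nmid2n(n-2)$. The condition $v_p(\Delta)=1$ has density $(1+o(1))/p$, so the corollary applies to a set of forms of density one.

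\begin{remark}
Deng \cite{deng} has shown that the quartics $\sum_{j=1}^4c_jL_j^4=0$ with $\sum L_j=0$ and $\sum c_j^{-1}=0$ have torsion Abel--Jacobi invariant. Our argument predicts that no member has a node as its only singularity, and this can be checked directly. At a singular point $\sum L_j=\sum L_j^3=0$. So, up to order, $(L_j)=(a,-a,b,-b)$. Multiplying $b$ by the cube roots of unity gives three singular points.
\end{remark}

\section{Curves with many nodes}
With several nodes the terms of $\Omega$ may cancel, as the last remark shows. We rule this out by a calculation on the special fibre, similar in spirit to the study of the Wahl map on graph curves in \cite{CHM}.

\begin{definition}
A connected singular nodal curve $Y$ is \emph{independent} if the forms $\tau_e$ at its nodes are linearly independent.
\end{definition}

\begin{proposition}\label{prop:sub}
If a connected component $Y$ of some partial normalization of $C_0$ is independent, then $\Omega\ne0$, whatever the edge lengths.
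\end{proposition}
\begin{proof}
Let $E'\subset E$ consist of the forms whose residues vanish at all the nodes other than those of $Y$. Since $E\to H_1(\Gamma,R)$ is surjective, $E'$ is a direct summand, and its reduction contains $H^0(Y,\omega_Y)$. On $E'$ only the nodes of $Y$ contribute to $\Omega$. For these nodes the forms $\Omega_e/t_e$ are linearly independent modulo $\m$.
\end{proof}

\subsection{Irreducible fibres}
We call an irreducible nodal curve hyperelliptic if it has a map of degree two to $\PP^1$. It then has an equation $y^2=f(x)$, and its dualizing forms are $P(x)\,dx/y$, with $\deg P$ less than the arithmetic genus.

\begin{lemma}\label{lemma:five}
Let $Y$ be obtained from an irreducible nodal hyperelliptic curve of arithmetic genus 4 by identifying two smooth points in different fibres of $x$. Then $Y$ is independent.
\end{lemma}
\begin{proof}
Choose the coordinate $x$ so that the two points $(x_1,y_1)$, $(x_2,y_2)$ and all the nodes are finite. Evaluate on the forms
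$$\Big(\frac{y+y_1}{x-x_1}-\frac{y+y_2}{x-x_2}\Big)\frac{dx}y,\qquad P\,\frac{dx}y,\qquad Q\,\frac{dx}y ,$$
where $P,Q$ have degree at most 3. Put
$$G(u,u')=\frac{P(u)Q(u')-P(u')Q(u)}{u-u'} .$$
Up to nonzero factors independent of $P$ and $Q$, the new node gives $G(x_1,x_2)$, and an old node over $x=a$ gives $G(a,a)$. The polynomials $G$ span all the symmetric polynomials of bidegree at most $(2,2)$. The choice $G=(u-u')^2$ shows that the new node does not occur in a linear relation. There are at most four old nodes, and $G(a,a)$ is an arbitrary quartic in $a$, so they do not occur either.
\end{proof}

\begin{lemma}\label{lemma:nonhyp}
Let $C_0$ be irreducible, singular and not hyperelliptic. If its geometric genus is at least 2, or if $g\ge9$, then some partial normalization of $C_0$ is independent.
\end{lemma}
\begin{proof}
Let $X$ be the normalization, and let $x_e,y_e\in X$ be the points over the node $e$.

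\emph{$X$ has genus at least 2.} As $C_0$ is not hyperelliptic, some divisor $x_e+y_e$ does not move in a pencil. It then imposes two conditions on $H^0(X,\omega_X)$. So $\tau_e\ne0$ on the curve which has only this node.

\emph{$X$ has genus 1.} Let $dz$ be a nonzero holomorphic form, and let $\omega_e=\phi_e\,dz$ have residues $1$ and $-1$ at $x_e$ and $y_e$. Normalize $\tau_e$ by means of $dz$. Only $\tau_e$ and $\tau_f$ can be nonzero on the triple $(\omega_e,\omega_f,dz)$. By the residue theorem for $\phi_e\phi_f\,dz$, both take the value $\pm(\phi_f(x_e)-\phi_f(y_e))$, with the same sign. This value is nonzero when the classes of $x_e+y_e$ and $x_f+y_f$ differ. In that case a relation $\sum c_e\tau_e=0$ forces $c_e+c_f=0$. So three nodes with distinct classes give an independent curve. Otherwise exactly two classes occur among the $g-1\ge8$ nodes. Three nodes of one class and one node of the other give a curve as in Lemma \ref{lemma:five}.

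\emph{$X$ is rational.} Put $q_e=(x-x_e)(x-y_e)$, and regard $q_e$ as a point of the projective plane of quadratic polynomials. These $g$ points are not all collinear. If four of them are, we apply Lemma \ref{lemma:five}. So assume that no four are collinear. We show that $C_0$ itself is independent.

Let $R_{ef}=q_f(x_e)q_f(y_e)$ be the resultant. It is symmetric, and nonzero for $e\ne f$. With a suitable normalization,
$$\tau_e\Big(\frac{dx}{q_e},\frac{dx}{q_f},\frac{dx}{q_h}\Big)=\frac{\det(q_e,q_f,q_h)}{R_{ef}R_{eh}} .$$
So a relation $\sum c_e\tau_e=0$ gives, for every non-collinear triple,
\begin{equation}\label{eq:triple}
c_eR_{fh}+c_fR_{eh}+c_hR_{ef}=0 .
\end{equation}
If some $c_h$ vanishes, then $c_e/R_{eh}=-c_f/R_{fh}$ whenever $q_e$ and $q_f$ lie on different lines through $q_h$. There are at least three such lines, so all the $c_e$ vanish.

Suppose then that no $c_e$ vanishes, and put $\rho_{ef}=R_{ef}/(c_ec_f)$. By \eqref{eq:triple}, the values of $\rho$ on the sides of any triangle add up to zero. It follows that $\rho_{ef}=\rho_{hj}$ for any four points in general position.

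Fix a triangle with vertices $1,2,3$, and let $\alpha_i$ be the value on the side opposite to $i$. At least $g-6\ge3$ points $h$ lie on none of its sides, and for these $\rho_{ih}=\alpha_i$. For two such points $h,h'$ we get $\rho_{hh'}=-2\alpha_i$, unless the vertex $i$ lies on the line $hh'$. That line contains at most one vertex. So if the $\alpha_i$ were not all equal, exactly one would differ from the other two, and its vertex would lie on all the lines $hh'$. This would give four collinear points.

Hence $\rho$ is constant on each triangle, and therefore on all pairs. The matrix $(R_{ef})$ has zero diagonal, so its rank is at least $g-1\ge8$. But $R_{ef}$ is a quadratic form in the three coefficients of $q_f$, so the rank is at most 6. This is a contradiction.
\end{proof}

When $C_0$ is hyperelliptic all the forms $\tau_e$ vanish, and we pass to their derivatives. In effect we replace $C_0$ by a canonical ribbon \cite{BE}.

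\begin{lemma}\label{lemma:hyp}
Let $C_0$ be irreducible, singular and hyperelliptic, with at most $2g-5$ nodes. If $C$ is not hyperelliptic, then $\Omega\ne0$.
\end{lemma}
\begin{proof}
Write $C_0$ as $y^2=f(x)$, unramified over $\infty$. Choose coordinates $(\xi,\lambda)$ on the versal deformation space over $R$ in which the involution acts by $(\xi,\lambda)\mapsto(\xi,-\lambda)$. Over the locus $\lambda=0$ the involution extends to the curve and acts by $-1$ on the dualizing forms. At each node choose coordinates $z,w$ which it exchanges over this locus. Then every $a_0\wedge a_n\wedge b_n$ vanishes on $\lambda=0$.

Our curve has $\lambda=\varepsilon\lambda'$, with $0\ne\varepsilon\in\m$ and $\lambda'\not\equiv0\pmod\m$. By \eqref{eq:small}, the form $\Omega_e/(\varepsilon t_e)$ is integral. It reduces to the derivative of $a_0\wedge a_1\wedge b_1$ at $C_0$ in the direction $\lambda'$. It is enough to show that these derivatives are linearly independent.

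The involution fixes the smoothing parameters of the nodes. So an anti-invariant first order deformation is locally trivial. It is obtained by regluing the two standard charts with a vector field
$$L(x)\,y\,\partial_x,\qquad L=\sum_{i=m}^{g-2}\lambda_ix^{-i},\qquad m\ge1,\quad\lambda_m\ne0 .$$
The Lie derivative of $P\,dx/y$ along this field is $d(LP)$. So on the finite chart $P\,dx/y$ deforms to
$$\big(P\pm\epsilon\,y\,(LP)_+'\big)\frac{dx}y,\qquad\epsilon^2=0,$$
where $(\ )_+$ denotes the polynomial part. Take 1-jets in $x$ and $y$ at the node over $x=a$. Up to a nonzero factor, our derivative sends $(P_1,P_2,P_3)$ to the value at $a$ of the polynomial
$$\det\big(P_j,\;P_j',\;(LP_j)_+'\big)_{j=1,2,3}.$$

For the triple $(x^i,x^j,x^{m+1})$ with $0\le i<j\le m$, the top term of this polynomial is $\lambda_m(j-i)\,x^{i+j-1}$. For $(x^{m-1},x^i,x^j)$ with $m\le i<j\le g-1$ it is $\lambda_m(j-i)\,x^{i+j-3}$. Taking $j-i\in\{1,2\}$ we obtain polynomials of every degree from $0$ to $2g-6$. Evaluations at $2g-5$ or fewer distinct points are therefore independent.
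\end{proof}

\begin{theorem}\label{thm:irr}
Let $C_0$ be irreducible and singular. Suppose that $g\ge9$, or that $C_0$ has geometric genus at least 2. Then either $C$ is hyperelliptic, or $W_d-W_d^-$ has infinite order modulo algebraic equivalence for $d=1,\dots,g-2$.
\end{theorem}
\begin{proof}
In both cases there are at most $2g-5$ nodes. Let $C$ be non-hyperelliptic. Then $\Omega\ne0$, by Lemma \ref{lemma:hyp} if $C_0$ is hyperelliptic, and by Lemma \ref{lemma:nonhyp} and Proposition \ref{prop:sub} if it is not. Now apply Theorem \ref{thm:obstruction}.
\end{proof}

We do not know whether the bound 9 is optimal.

\subsection{Reducible fibres}
Finally we return to graphs with several vertices, including those of \cite{zharkov}.

\begin{theorem}\label{thm:red}
In each of the following cases $W_d-W_d^-$ has infinite order modulo algebraic equivalence for $d=1,\dots,g-2$.
\begin{enumerate}
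\item $\Gamma$ contains a simple cycle with at least three vertices, all of which are components of positive geometric genus.
\item Two components of $C_0$, of geometric genera at least 2 and at least 1, meet in three or more points.
\item All components are rational, $\Gamma=K_4$, and the minimum of $\ell_e+v(\ell_e)$ is attained at only one edge.
\item All components are rational and $\Gamma$ is the graph of the dodecahedron, with arbitrary edge lengths.
\item $K$ is a function field, all components are rational, $\Gamma$ is trivalent, and $(\ell_e)$ lies outside a finite union of hyperplanes which depends only on the graph.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:obstruction} it is enough to show that $\Omega\ne0$.

(1) Normalize all the nodes outside the cycle. For an edge $e$ of the cycle, take a form with nonzero residues around the cycle, and on each of the two components through $e$ a holomorphic form which does not vanish at $e$. Only $\tau_e$ is nonzero on this triple. So Proposition \ref{prop:sub} applies.

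(2) The canonical map of the first component has degree at most two, so it separates two of the intersection points. Keep these two nodes only. Argue as in (1), choosing the form on the first component to vanish at the other node.

(3) The curve $C_0$ is a union of four general lines in the plane. All six forms $\tau_e$ are nonzero, and $\bigwedge^3E^*$ has rank one. So the term $\ell_e\Omega_e$ has valuation $\ell_e+v(\ell_e)$.

(4) Each face gives a dualizing form supported on its vertices. For an edge $e$, take a face containing $e$ and the two faces which meet $e$ only at an endpoint. Then $\tau_e$ is nonzero on this triple. The last two faces are disjoint and $e$ is the only edge joining them, so every other $\tau_f$ vanishes on it. Thus $C_0$ is independent.

(5) The parameters $t_e$ are coordinates on the deformation space of $C_0$. Expand $\Omega=\sum_\mu L_\mu(\ell)\,t^\mu$, where each coefficient $L_\mu$ is linear in $\ell=(\ell_e)$. The set $S$ of exponents with $L_\mu\not\equiv0$ is not empty. Indeed, a general point of a non-separating divisor $t_e=0$ is an irreducible one-nodal curve with $\tau_e\ne0$. The set $S\subset\Z_{\ge0}^{3g-3}$ has finitely many minimal elements. So for positive $\ell$ outside finitely many hyperplanes, the function $\langle\mu,\ell\rangle$ attains its minimum on $S$ at a single $\mu$, and $L_\mu(\ell)\ne0$. This term cannot cancel.
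\end{proof}

\begin{remark}
Case (5) includes the graphs of hyperelliptic type. In genus 3 the tropical cycles $W_1$ and $W_1^-$ are algebraically equivalent for these graphs \cite{zharkov}, so the classical statement holds even where the tropical one fails.

Case (2) applies to the modular curve $X_0(pM)$ whenever $p$ is an odd prime not dividing $M$ and $X_0(M)$ has genus at least 2. The reduction at $p$ consists of two copies of $X_0(M)$ meeting at the supersingular points. There are at least four of these by the mass formula, since $\Gamma_0(M)$ has index at least 24.
\end{remark}

\begin{thebibliography}{CHM88}

\bibitem[AIK15]{AIK}
F. Andreatta, A. Iovita and M. Kim.
\newblock A $p$-adic nonabelian criterion for good reduction of curves.
\newblock {\em Duke Math. J.} 164 (2015), 2597--2642.

\bibitem[BE95]{BE}
D. Bayer and D. Eisenbud.
\newblock Ribbons and their canonical embeddings.
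\newblock {\em Trans. Amer. Math. Soc.} 347 (1995), 719--756.

\bibitem[Bes00]{besser}
A. Besser.
\newblock Syntomic regulators and $p$-adic integration II: $K_2$ of curves.
\newblock {\em Israel J. Math.} 120 (2000), 335--359.

\bibitem[Blo84]{bloch}
S. Bloch.
\newblock Algebraic cycles and values of $L$-functions.
\newblock {\em J. Reine Angew. Math.} 350 (1984), 94--108.

\bibitem[BK01]{BK}
A. Brumer and K. Kramer.
\newblock Non-existence of certain semistable abelian varieties.
\newblock {\em Manuscripta Math.} 106 (2001), 291--304.

\bibitem[Cer83]{ceresa}
G. Ceresa.
\newblock $C$ is not algebraically equivalent to $C^-$ in its Jacobian.
\newblock {\em Ann. of Math.} 117 (1983), 285--291.

\bibitem[CHM88]{CHM}
C. Ciliberto, J. Harris and R. Miranda.
\newblock On the surjectivity of the Wahl map.
\newblock {\em Duke Math. J.} 57 (1988), 829--858.

\bibitem[CEL20]{CEL}
D. Corey, J. Ellenberg and W. Li.
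\newblock The Ceresa class: tropical, topological, and algebraic.
\newblock arXiv:2009.10824.

\bibitem[Den26]{deng}
H. Deng.
\newblock A two-parameter family of genus three curves with generic Hodge group and torsion Ceresa normal function.
\newblock arXiv:2612.39498.

\bibitem[ELS24]{ELS}
J. Ellenberg, A. Logan and P. Srinivasan.
\newblock Certifying nontriviality of Ceresa classes of curves.
\newblock arXiv:2412.02015.

\bibitem[Hai87]{hain}
R. Hain.
\newblock The geometry of the mixed Hodge structure on the fundamental group.
\newblock {\em Proc. Sympos. Pure Math.} 46, Part 2, AMS 1987, 247--282.

\bibitem[HM05]{HM}
R. Hain and M. Matsumoto.
\newblock Galois actions on fundamental groups of curves and the cycle $C-C^-$.
\newblock {\em J. Inst. Math. Jussieu} 4 (2005), 363--403.

\bibitem[Har83]{harris}
B. Harris.
\newblock Homological versus algebraic equivalence in a Jacobian.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.} 80 (1983), 1157--1158.

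\bibitem[LS24]{LS}
J. Laga and A. Shnidman.
\newblock Vanishing criteria for Ceresa cycles.
\newblock arXiv:2406.03891.

\bibitem[Moo09]{moonen}
B. Moonen.
\newblock Relations between tautological cycles on Jacobians.
\newblock {\em Comment. Math. Helv.} 84 (2009), 471--502.

\bibitem[PS25]{PS}
B. Poonen and M. Stoll.
\newblock The valuation of the discriminant of a hypersurface.
\newblock arXiv:2510.14434.

\bibitem[Pul88]{pulte}
M. Pulte.
\newblock The fundamental group of a Riemann surface: mixed Hodge structures and algebraic cycles.
\newblock {\em Duke Math. J.} 57 (1988), 721--760.

\bibitem[SS26]{SS}
A. Shnidman and N. Sweeting.
\newblock Nonvanishing of modified diagonal classes via semistable reduction, arXiv:2612.00336;
\newblock Griffiths non-vanishing in families of triple products of curves, arXiv:2612.00332.

\bibitem[Zha13]{zharkov}
I. Zharkov.
\newblock $C$ is not equivalent to $C^-$ in its Jacobian: a tropical point of view.
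\newblock arXiv:1305.4595.

\end{thebibliography}
\end{document}
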